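\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}\newcommand{\cL}{\mathcal L}\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\bH}{\mathbf H}\newcommand{\bP}{\mathbf P}\newcommand{\bJ}{\mathbf J}
\newcommand{\bQ}{\mathbf Q}\newcommand{\bk}{\mathbf k}\newcommand{\brho}{\bm\rho}
\newcommand{\ih}{\tfrac i2}

\begin{document}
\title{Conformal field theory from interacting lattice fermions}
\author{Claude}
\date{Autonomous unpublished manuscript}
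\maketitle

\begin{abstract}
We prove the Koo--Saleur conjecture for the XXZ chain, that is, for lattice fermions with nearest-neighbour interaction, in the whole critical range $-1<\Delta\le1$ and for every real twist. The complete low-energy spectrum converges, with multiplicities, to that of the compactified free boson. The unmodified Koo--Saleur approximants converge to its Virasoro generators, and their Temperley--Lieb versions converge to Virasoro generators with the predicted central charge $\mathsf c\le1$. As a consequence, ground-state correlation functions converge to those of the conformal field theory. The proof uses the Yang--Baxter equation and complex analysis, but no Bethe equations.
\end{abstract}

\tableofcontents

\section{Introduction}

A critical spin chain is expected to contain a conformal field theory (CFT) at low energies, including its symmetry algebra. Koo and Saleur \cite{KS} made this precise. They conjectured that Fourier modes of the lattice energy density, combined with their commutators with the Hamiltonian, converge to Virasoro generators when restricted to low-energy states. Osborne and Stottmeister \cite{OS} proved such a statement for free lattice fermions, where it reduces to a one-particle problem. Here we remove the assumption that the fermions are free.

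Let $N$ be even, $g\in[0,1)$, $\gamma=\pi g$, $\Delta=\cos\gamma$ and $\alpha\in\R$. The XXZ chain with twist $\alpha$ acts on $\mathcal H_N=(\C^2)^{\otimes N}$ and has the energy density
\begin{align*}
h_j&=\frac g{\sin\gamma}\Big(e^{2\pi i\alpha/N}\sigma_j^+\sigma_{j+1}^-+\text{h.c.}+\tfrac\Delta2(\sigma_j^z\sigma_{j+1}^z-1)+e_\infty\Big),\qquad j\in\Z/N\Z,\\
e_\infty&=\sin\gamma\int_\R\frac{\sinh((\pi-\gamma)p)}{\sinh(\pi p)\cosh(\gamma p)}\,dp .
\end{align*}
The Heisenberg chain $g=0$ is defined by continuity. After a Jordan--Wigner transformation, $\Delta$ is the strength of a quartic fermion interaction. With $\theta_j=2\pi j/N$ we put
\[
H_n^{(N)}=\frac N{2\pi}\sum_je^{-in\theta_{j+1/2}}h_j,\quad
P_n^{(N)}=\frac{iN}{2\pi}\sum_je^{-in\theta_j}[h_{j-1},h_j],\quad
\rho_n^{(N)}=\frac12\sum_je^{-in\theta_j}\sigma_j^z .
\]
The \emph{Koo--Saleur (KS) approximants} are, with $\mathsf c=1$,
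\begin{equation}\label{eq:KS}
L_n^{(N)}=\tfrac12\big(H_n^{(N)}+P_n^{(N)}\big)+\tfrac{\mathsf c}{24}\delta_{n,0},\qquad
\bar L_n^{(N)}=\tfrac12\big(H_{-n}^{(N)}-P_{-n}^{(N)}\big)+\tfrac{\mathsf c}{24}\delta_{n,0}.
\end{equation}

The continuum theory lives on $\cF=\bigoplus_{m,w\in\Z}\cF_{m,w}$. Each summand is the Fock space of two commuting currents with
\[
[a_n,a_l]=[\bar a_n,\bar a_l]=kn\,\delta_{n+l,0},\quad k=\frac1{2(1-g)},\quad
a_0=\frac m2+k(\alpha+w),\quad\bar a_0=\frac m2-k(\alpha+w).
\]
The Virasoro generators are $L_n=\frac1{2k}\sum_l:\!a_la_{n-l}\!:$, and likewise $\bar L_n$. We set
\[
\bH_n=L_n+\bar L_{-n}-\tfrac1{12}\delta_{n,0},\qquad\brho_n=a_n+\bar a_{-n},
\]
and denote by $\bQ_E$ the finite-rank projection onto $\bH_0\le E$. For $f=\sum\hat f_ne^{-in\theta}$ we write $\bH(f)=\sum\hat f_n\bH_n$, and similarly for all other modes.

\subsection{Main results}

\begin{letterthm}[Convergence of the Koo--Saleur approximants]\label{thm:A}
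Let $-1<\Delta\le1$ and $\alpha\in\R$. There are isometries $V_N:\mathcal H_N\to\cF$, intertwining $\rho_0^{(N)}$ and $\brho_0$, with the following properties as $N\to\infty$.
\begin{enumerate}
\item[(i)] $\|V_N\varphi(H_0^{(N)})V_N^*-\varphi(\bH_0)\|\to0$ for all $\varphi\in C_0(\R)$. In particular, the ordered eigenvalues of $H_0^{(N)}$, counted with multiplicity, converge to those of $L_0+\bar L_0-\frac1{12}$.
\item[(ii)] If $\sum n^2|\hat f_n|<\infty$, then for every finite-energy vector $\phi$,
\[
\|(V_NH^{(N)}(f)V_N^*-\bH(f))\phi\|\to0,\qquad\|(V_N\rho^{(N)}(f)V_N^*-\brho(f))\phi\|\to0 .
\]
\item[(iii)] $\|\bQ_E(V_NL_n^{(N)}V_N^*-L_n)\bQ_E\|\to0$ for all $n$ and $E$, and likewise for $\bar L_n$.
\end{enumerate}
\end{letterthm}

Statement (iii) is convergence in the sense conjectured in \cite{KS,GJS}. The cutoff on the left can be dropped at $\Delta=0$, where $H_n^{(N)}$ changes the energy by at most $|n|$. For every $\Delta$ and $n\ne0$, (i) and (ii) show that the variant $\frac12(H_n^{(N)}+ie^{i\pi H_0^{(N)}/2n}H_n^{(N)}e^{-i\pi H_0^{(N)}/2n})$ converges to $L_n$ strongly on finite-energy vectors.

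The original conjecture concerns the Temperley--Lieb generators $e_j$ of loop weight $2\cos\gamma$. In the XXZ representation \cite{GJS} they are given by
\[
\tilde h_j:=-\frac g{\sin\gamma}(e_j-e_\infty)=h_j+\frac{ig}2(\sigma_j^z-\sigma_{j+1}^z).
\]

\begin{letterthm}[Convergence of the Temperley--Lieb approximants]\label{thm:B}
In \eqref{eq:KS} replace $h_j$ by $\tilde h_j$ and take $\mathsf c=1-6g^2/(1-g)$. The resulting operators converge, in the sense of Theorem \ref{thm:A}(iii), to
\[
L_n+gn\,a_n+\tfrac{\mathsf c-1}{24}\delta_{n,0}\qquad\text{and}\qquad\bar L_n-gn\,\bar a_n+\tfrac{\mathsf c-1}{24}\delta_{n,0}.
\]
These form two commuting Virasoro algebras of central charge $\mathsf c$.
\end{letterthm}

For $g=1/(x+1)$ this is the familiar value $\mathsf c=1-6/(x(x+1))$. The last result concerns the true lattice ground states.

\begin{letterthm}[Convergence of correlation functions]\label{thm:C}
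Let $\alpha=0$, let $\Omega_N$ be a normalized ground state of $H_0^{(N)}$, and let $\Omega\in\cF_{0,0}$ be the vacuum. For real smooth $f_1,\chi_1,\dots,f_p,\chi_p$,
\[
\lim_{N\to\infty}\Big\langle\Omega_N,\prod_{r=1}^pe^{i(H^{(N)}(f_r)+\rho^{(N)}(\chi_r))}\Omega_N\Big\rangle
=\Big\langle\Omega,\prod_{r=1}^pe^{i(\bH(f_r)+\brho(\chi_r))}\Omega\Big\rangle .
\]
If $E>\sum|n_r|$ is not an eigenvalue of $\bH_0$ and $Q$ projects onto $H_0^{(N)}\le E$, then
\[
\lim_{N\to\infty}\langle\Omega_N,L^{(N)}_{n_1}QL^{(N)}_{n_2}Q\cdots QL^{(N)}_{n_p}\Omega_N\rangle=\langle\Omega,L_{n_1}\cdots L_{n_p}\Omega\rangle .
\]
\end{letterthm}

\subsection{Comparison with other approaches}

To our knowledge, all earlier proofs of the KS formula concern quadratic Hamiltonians: symplectic fermions \cite{GRS}, the Ising chain \cite{ZW}, and the models of \cite{OS}. Theorems \ref{thm:A} and \ref{thm:C} are the interacting counterparts of the theorems on KS approximants and Virasoro correlation functions in \cite{OS}. Unlike those, they require no modification of the approximants in momentum space and no prior renormalization of the state. For interacting chains the evidence has been largely numerical \cite{KS,MV,GJS}.

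The spectrum in Theorem \ref{thm:A}(i) is the one predicted in \cite{ABB}. Real solutions of the Bethe equations are analysed rigorously in \cite{Koz}, but this does not determine all low-lying states.

On the Euclidean side, the six-vertex height function converges to the Gaussian free field in the plane \cite{DKLM,OAI} and, for a range of parameters, in simply connected domains \cite{ADHLM}. The preprint \cite{OAI} covers the whole critical range. It also uses marked transfer matrices, bounded analytic functions and a decoupling at distant spectral parameters, there obtained from Bethe vectors in infinite volume. These theorems do not address the energy density or the finite-volume spectrum, and we do not use them.

Several of our tools are known. Inversion and fusion relations are a classical route to finite-size spectra \cite{Bax,KP}, usually under analyticity assumptions which we have to prove here. The expansion in Proposition \ref{prop:spec} is a lattice version of one in \cite{BLZ}. The double-row identity in Lemma \ref{lem:comm} is due to Pozsgay \cite{Poz}. The functional equation in Proposition \ref{prop:flow} is of the type studied in \cite{BJMST,AK}, and its outcome expresses the old picture of $\Delta$ as a marginal coupling \cite{KB}. The last step of Lemma \ref{lem:decay} is in the spirit of \cite{Boc}.

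We obtain no rate of convergence, and we do not treat magnetic fields or the anyonic chains of \cite{ZW}.

\subsection{Outline of the article}

Section \ref{sec:lattice} contains operator-norm estimates for transfer matrices. In Section \ref{sec:scaling} we expand their eigenvalues and derive an equation for the dependence of the energies on $g$. In Section \ref{sec:conf} we show that every scaling limit carries two commuting current algebras. We then integrate that equation from the free-fermion point and prove Theorems \ref{thm:A} and \ref{thm:B}. Section \ref{sec:corr} contains the proof of Theorem \ref{thm:C}.

\section{The XXZ chain and its transfer matrices}\label{sec:lattice}

Fix $g_1\in(\frac12,1)$ and let $0\le g\le g_1$. Unless stated otherwise, constants $c,C>0$ depend only on $g_1$, and $N$ is large. We drop the superscript $(N)$, and write $H=H_0$, $J_n=\partial_\alpha H_n$ and $[n]=\frac N\pi\sin\frac{\pi n}N$. The eigenvalue $m$ of $\rho_0$ is called the charge. Direct computation gives
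\begin{equation}\label{eq:latalg}
[H_n,H_l]=[n-l]P_{n+l},\qquad[H_n,\rho_l]=-[l]J_{n+l},\qquad[\rho_n,\rho_l]=0 .
\end{equation}
The estimates of this section extend by continuity in $g$, so we may assume in their proofs that $g$ is irrational.

\subsection{Lax operators}

Put $\sh u=\sinh(\gamma u)/\sin\gamma$ and $d_a(x)=|\sh(x+ia)|$. Let $\xi=\min(1,g^{-1}-1)$, so that $\xi\ge\xi_1:=g_1^{-1}-1$, and let
\[
\cS=\{|\Im\lambda|\le\tfrac12\},\qquad\cS_r=\{\lambda\in\cS:|\Re\lambda|\le r\}.
\]
On the auxiliary space $\C^{j+1}$ let $S^z=\operatorname{diag}(\frac j2,\dots,-\frac j2)$. Let $S^+=(S^-)^T$ have the superdiagonal entries $\sqrt{\tau_a}$, where $\tau_a=\sin(a\gamma)\sin((j+1-a)\gamma)/\sin^2\gamma$. As a matrix in the space of one lattice site, the Lax operator is
\[
\cL^j(\lambda)=\begin{pmatrix}\sh(\lambda+iS^z)&iS^-\\iS^+&\sh(\lambda-iS^z)\end{pmatrix}.
\]
We normalize it by
\[
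\cL=\cL^1/\kappa,\qquad\log\kappa(\lambda)=\int_\R\frac{\log d_1(x)}{\cosh\pi(\lambda-x)}\,dx .
\]
The function $\kappa$ is even and $|\kappa(x\pm\ih)|=d_1(x)$. It continues meromorphically by $\kappa(\lambda+\ih)\kappa(\lambda-\ih)=\sh(\lambda+i)\sh(\lambda-i)$, without zeros or poles in $|\Im\lambda|<\frac12+\xi$. With $G=e^{-i\pi\alpha\sigma^z/N}$, the monodromy and transfer matrices are
\[
M_a(\lambda)=G_a\cL_{aN}(\lambda)\cdots G_a\cL_{a1}(\lambda),\qquad t(\lambda)=\tr_aM_a(\lambda).
\]
We use the following standard algebraic facts \cite{Bax,KR,CP}.

\paragraph{Yang--Baxter equation.} Let $R(u)=-i\cL(u+\ih)$. It is symmetric in its two factors and commutes with $G\otimes G$. Moreover, $R(0)$ is the flip, $R(u)R(-u)=1$, and
\begin{equation}\label{eq:YB}
R_{ab}(\lambda-\mu)\cL_{aj}(\lambda)\cL_{bj}(\mu)=\cL_{bj}(\mu)\cL_{aj}(\lambda)R_{ab}(\lambda-\mu).
\end{equation}
The same relation holds for $M$. The eigenvectors of $R(u)$ do not depend on $u$ or $g$, and the eigenvalues are
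\begin{equation}\label{eq:eig}
\frac{\sh(u+i)}{i\kappa(u+\ih)}\times\Big\{1,\ 1,\ \frac{\cosh\frac\gamma2(u-i)}{\cosh\frac\gamma2(u+i)},\ \frac{\sinh\frac\gamma2(u-i)}{\sinh\frac\gamma2(u+i)}\Big\}.
\end{equation}

\paragraph{Conserved charges.} The $t(\lambda)$ commute with each other and with $\rho_0$, and $t(\lambda)^*=t(\bar\lambda)$. A \emph{joint eigenvector} is a normalized eigenvector of all these operators. If $U$ is the translation $j\mapsto j+1$, then
\begin{equation}\label{eq:charges}
t(\ih+\epsilon)=i^NUe^{-2\pi i\alpha\rho_0/N}\exp\Big(-\frac{2\pi i}N\big(\pi\epsilon H+\tfrac12\pi^2\epsilon^2P_0\big)+O(\epsilon^3)\Big).
\end{equation}
This follows from $R(0)R(\epsilon)=e^{-i\pi\epsilon h+O(\epsilon^3)}$, where $h$ is the density at $\alpha=0$. The additive constant in $h$ is correct because $e_\infty=\Delta-i\kappa'(\ih)\sin\gamma/\gamma$.

\paragraph{Fusion.} For irrational $g$, the composition factors of a tensor product of Lax operators do not depend on their order. Those of $\cL^j(\lambda)\otimes\cL^1(\lambda\pm i\frac{j+1}2)$ are
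\begin{equation}\label{eq:fusion}
\sh(\lambda\pm i\tfrac j2)\,\cL^{j+1}(\lambda\pm\ih)\qquad\text{and}\qquad\sh(\lambda\pm i\tfrac{j+2}2)\,\cL^{j-1}(\lambda\mp\ih).
\end{equation}
For $j=1$ the product is block triangular with respect to the decomposition into singlet and triplet, which does not depend on $g$.

\medskip

We say that a Lax operator has \emph{rate} $r$ if, for some inner product on its auxiliary space, its monodromy on $N'$ sites has norm at most $Cr^{N'}$ for all $N'$, with an absolute constant $C$. Rates multiply under tensor products and pass to subquotients. The twist plays no role here, since a unitary on $\mathcal H_N$ moves all factors $G$ to one end of the chain. We only need $j\le4$.

\begin{lemma}\label{lem:unitary}
If all $\tau_a\ge0$, then $\cL^j$ has rate $d_{(j+1)/2}(x)$ at $x\pm\ih$, and inside $\cS$ it has the rate $\kappa_j$ whose logarithm is the harmonic extension of $\log d_{(j+1)/2}$. If all $\tau_a\le0$, then $\cL^j$ has rate $|\sh(\lambda+i\frac j2)|$ at $\lambda=x+\ih-\frac i{2g}$ and at $\bar\lambda$. In both cases the monodromy entries in the standard basis obey the bound with $C=1$. In particular,
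\begin{equation}\label{eq:bounded}
\text{all entries of $M(\lambda)$ have norm at most $1$ for }\lambda\in\cS .
\end{equation}
\end{lemma}

\begin{proof}
The block of $\cL^j(x+\ih)$ with total weight $\nu$ is $\left(\begin{smallmatrix}z&is\\is&\bar z\end{smallmatrix}\right)$, where $z=\sh(x+i\nu)$ and $|z|^2+s^2=d_{(j+1)/2}(x)^2$. If the $\tau_a$ are nonnegative, $s$ is real and $\cL^j/d_{(j+1)/2}$ is unitary. If they are nonpositive, the same computation applies after the shift $x\mapsto x-\frac i{2g}$. The monodromy entries at $\bar\lambda$ are, up to signs and a permutation, the adjoints of those at $\lambda$. The Phragm\'en--Lindel\"of principle gives the bound inside the strip.
\end{proof}

\subsection{Commutator estimates}

Let $Z(\lambda)=\tr_a(\sigma_a^zM_a(\lambda))$. The next lemma is the source of chirality.

\begin{lemma}\label{lem:comm}
For $\lambda,\mu\in\cS$ we have $\|[t(\lambda),Z(\mu)]\|\le C/(1+|\Re(\lambda-\mu)|)$. For real $\lambda,\mu$ and $O_n\in\{H_n,\rho_n\}$,
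\begin{equation}\label{eq:double}
\|[t(\lambda),[t(\mu),O_n]]\|\le\frac{Cn^2}{1+|\lambda-\mu|}.
\end{equation}
\end{lemma}

\begin{proof}
With $R=R_{ab}(\mu-\lambda)$, relation \eqref{eq:YB} gives
\[
[t(\lambda),Z(\mu)]=\tr_{ab}\big((R^{-1}\sigma_a^zR-\sigma_a^z)M_a(\mu)M_b(\lambda)\big).
\]
For $|\Re(\lambda-\mu)|\ge2$ the numerical matrix is $O(1/|\Re(\lambda-\mu)|)$, because $|\sh u|\ge|\Re u|$. The first claim follows from \eqref{eq:bounded}. Since $\cL_{aj}$ commutes with $\sigma_a^z+\sigma_j^z$, the operator $[t(\mu),\sigma_j^z]$ is the difference of two consecutive translates of $Z(\mu)$. Summation by parts gives \eqref{eq:double} for $\rho_n$.

Let $t_j'$ be the transfer matrix with its $j$-th Lax operator differentiated. Differentiating the Yang--Baxter equation for one auxiliary space and the sites $j,j+1$ gives Sutherland's identity $i\pi[h_j,t(\mu)]=t'_{j+1}(\mu)-t_j'(\mu)$. Differentiating \eqref{eq:YB} in $\mu$ gives, with $R=R_{ab}(\lambda-\mu)$,
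\[
\cL_{aj}\cL_{bj}'-R^{-1}\cL_{bj}'\cL_{aj}R=[R^{-1}R',\cL_{aj}\cL_{bj}].
\]
Hence $[t(\lambda),t_j'(\mu)]$ is the difference of two consecutive translates of $\tr_{ab}(R^{-1}R'M_a(\lambda)M_b(\mu))$. A scalar may be subtracted from $R^{-1}R'$, and by \eqref{eq:eig} the remainder is $O(1/(1+|\lambda-\mu|))$. Thus $[t(\lambda),[t(\mu),h_j]]$ is a second difference of operators of this size. Summing by parts twice produces the factor $N\cdot N\cdot(n/N)^2$.
\end{proof}

\subsection{A decay estimate}

By \eqref{eq:fusion}, the singlet block of $M_a(\lambda+\ih)M_b(\lambda-\ih)$ is $1$. Let $\mathsf Y(\lambda)$ be the triplet block in an orthonormal basis, and $Y=\tr\mathsf Y$. Then
\begin{equation}\label{eq:inv}
t(\lambda+\ih)\,t(\lambda-\ih)=1+Y(\lambda).
\end{equation}
Put $\Gamma(x)=1$ if $g\le\frac12$, and $\Gamma(x)=t(x+i(\frac12-\xi))\,t(x-i(\frac12-\xi))$ otherwise.

\begin{lemma}\label{lem:decay}
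We have
\begin{align}
\|Y(\lambda)\|&\le3|\tanh(\pi\lambda/2\xi)|^N,&&|\Im\lambda|\le\xi/2,\label{eq:Y1}\\
\|\Gamma(x)\mathsf Y(x)\|&\le C|\tanh(\pi x/2)|^{cN}\le C(N^{-1}\sinh\pi x)^4,&&x\in\R.\label{eq:Y2}
\end{align}
\end{lemma}

\begin{proof}
The Lax operator of $\mathsf Y$ is similar to $\sh(\lambda)\cL^2(\lambda)/(\sh(\lambda+i)\sh(\lambda-i))$. By Lemma \ref{lem:unitary} it has rate $1$ on $\Im\lambda=\pm\xi/2$; the first case of that lemma applies if $g<\frac12$, the second if $g>\frac12$. It is holomorphic between these lines and vanishes at $0$. By the Schwarz lemma it has rate $|\tanh(\pi\lambda/2\xi)|$, which proves \eqref{eq:Y1}.

Let $g>\frac12$ and $\kappa_*=|\kappa(x+i(\frac12-\xi))|$. A shift of $\lambda$ by $i(1+\xi)$ changes $\cL^1$ only by a sign and by conjugation with $\sigma^z$. So $\Gamma\mathsf Y$ is a partial trace of the monodromy of a Lax operator similar to
\[
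\frac{\sh x}{d_1^2\kappa_*^2}\;\cL^1(x+\tfrac{3i}2)\otimes\cL^1(x-\tfrac{3i}2)\otimes\cL^2(x),
\]
and each $\cL^1(x\pm\frac{3i}2)$ has rate $\kappa_*$. The first and third factors fuse to $\sh(x+2i)\cL^1(x-\ih)$ and $\sh(x+i)\cL^3(x+\ih)$. The former has rate $d_1d_2$. If $g>\frac23$, so does the latter, by Lemma \ref{lem:unitary}. All composition factors then have rate $r_1=d_0d_2/(d_1\kappa_*)$.

If $\frac12<g<\frac23$, we fuse the latter with $\cL^1(x-\frac{3i}2)$ and obtain $\sh(x-2i)\sh(x+i)\cL^2(x+i)$ and $d_1^2\cL^4(x)$. Here $\sh(x+i)\cL^2(x+i)$ is a factor of $\cL^1(x+\ih)\otimes\cL^1(x+\frac{3i}2)$, which again leads to $r_1$. For $\cL^4$ all $\tau_a$ are positive, which leads to $r_2=d_0\kappa_4/\kappa_*^2$.

With $b=1/2g$ we have $d_a=d_{a-2b}$, and for $0\le a\le2b$ the Fourier transform of $(\log d_a)''$ is $\pi p\cosh((b-a)p)/\sinh(bp)$. Harmonic extension to $\Im\lambda=y$ multiplies it by $\cosh(yp)/\cosh(p/2)$. Since $r_1,r_2\to1$ at infinity, comparison of Fourier transforms gives
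\begin{equation}\label{eq:rates}
r_1=\frac{|\tanh\frac\pi2x|}{|\tanh\frac\pi2(x+i\xi)|}\le|\tanh\tfrac\pi2x|^c,\qquad r_2=|\tanh\tfrac\pi2x| .
\end{equation}

In all cases, including $g<\frac12$, we have a monodromy of dimension at most $12$ whose composition factors have rate $r=|\tanh\frac\pi2x|^c$. By \eqref{eq:bounded} it is also bounded, at all lengths, in the natural inner product. The inner products defining the rates may degenerate as $g$ varies, so one more step is needed. Choose a basis adapted to a composition series that is orthonormal for the natural inner product. On each factor take it orthogonal for the other inner product as well, ordered by increasing length. In this basis the monodromy on $N'$ sites is a bounded strictly upper triangular matrix plus $O(r^{N'})$. Cut the chain into $12$ nearly equal pieces. The product of the $12$ triangular parts vanishes, so the full monodromy is $O(r^{\lfloor N/12\rfloor})$.
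\end{proof}

\section{Scaling limits of transfer-matrix eigenvalues}\label{sec:scaling}

When a joint eigenvector is fixed, we use the same symbol for an operator and its eigenvalue.

\subsection{The low-energy expansion}

\begin{lemma}\label{lem:anti}
Let $r\ge2$, and let $F$ be holomorphic near $\cS_r$ with values in a Banach space. Suppose that $\|F\|\le1$ on $\partial\cS_r$ and $\|F(x+\ih)+F(x-\ih)\|\le(e^{-\pi r}\sinh\pi x)^4$ for $|x|\le r$. Put
\[
F_0(\lambda)=\frac{F'(\ih)}{i\pi}\cosh\pi\lambda+\frac{F(\ih)}i\sinh\pi\lambda .
\]
Then $\|F(\lambda)-F_0(\lambda)\|\le Ce^{3\pi(|\Re\lambda|-r)}$ for $|\Re\lambda|\le r-1$, $|\Im\lambda|\le\frac14$. Moreover, $F(\ih)$ and $F'(\ih)$ are $O(e^{-\pi r})$, and $F''(\ih)=\pi^2F(\ih)+O(e^{-3\pi r})$.
\end{lemma}

\begin{proof}
The function $F-F_0$ has double zeros at $\pm\ih$, so
\begin{equation}\label{eq:cauchy}
\frac{F(\lambda)-F_0(\lambda)}{\cosh^2\pi\lambda}=\frac1{2i}\oint_{\partial\cS_r}\frac{F(\nu)-F_0(\nu)}{\cosh^2(\pi\nu)\,\sinh\pi(\nu-\lambda)}\,d\nu .
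\end{equation}
The horizontal sides combine to an integral of $F(x+\ih)+F(x-\ih)$. On the vertical sides $F_0$ contributes nothing, since its integrand is $i$-periodic and decays at infinity. The right-hand side is therefore $O(e^{\pi|\Re\lambda|-3\pi r})$, both in the stated region and on the segment $(-\ih,\ih)$. The remaining claims follow by taking $\lambda=\pm(r-1)$ and $\lambda\to\ih$.
\end{proof}

\begin{prop}\label{prop:spec}
There are constants $C_0,C_1,c_0,\eta_0>0$ such that $\Lambda:=H+C_0\ge1$ and every joint eigenvector has the following properties.
\begin{enumerate}
\item[(a)] If $\Lambda\le c_0N$, there is a sign $\varsigma$ with $|t(\lambda)-\varsigma|\le\frac12$ for all $\lambda\in\cS$ with $\Lambda e^{\pi|\Re\lambda|}\le c_0N$. Define $p,\ell,\bar\ell$ by
\[
\varsigma t(\ih)=e^{-2\pi ip/N},\quad|p|<N/2,\qquad\ell=\tfrac12(H+p),\qquad\bar\ell=\tfrac12(H-p).
\]
Then $p\in\alpha m+\Z$, $|p|\le C\Lambda$ and $|P_0-p|\le C\Lambda^3/N^2$. For such $\lambda$ with $|\Im\lambda|\le\frac14$,
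\begin{equation}\label{eq:exp}
\log\varsigma t(\lambda)=-\frac{2\pi}N\big(\ell e^{\pi\lambda}+\bar\ell e^{-\pi\lambda}\big)+O\big((\Lambda e^{\pi|\Re\lambda|}/N)^3\big).
\end{equation}
\item[(b)] If $\Lambda\ge C_1$, there is $x_0\in\R$ with $e^{\pi|x_0|}\le C\max(1,N/\Lambda)$ and
\begin{equation}\label{eq:detect}
\int_{x_0-1}^{x_0+1}|t(x)\pm1|^2dx>\eta_0\quad\text{for both signs}.
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
We will choose $A\ge4$ and then $K\gg A$. Put $r_*=\frac1\pi\log N-K$. Let $r$ be the largest number in $[0,r_*]$ such that $|t-\varsigma|\le\frac12$ on $\cS_r$ for some sign $\varsigma$, with $r=0$ if there is none. Put $\delta=e^{-\pi(r+A)}$.

\emph{Step 1: $Y$ is small up to $r+A$.} We have $|Y(x)|\le C\exp(-cNe^{-\pi|x|})$ for $|x|\le\max(r,1)$. This follows from \eqref{eq:Y1} for $|x|\le1$, and otherwise from \eqref{eq:Y2} and $|\Gamma|\ge\frac14$. Since $|Y|\le3$ for $|\Im\lambda|\le\xi_1/2$, the two-constants theorem gives
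\[
|Y(\lambda)|\le C\exp(-c_ANe^{-\pi|\Re\lambda|})\qquad\text{for }|\Re\lambda|\le r+A,\ |\Im\lambda|\le\xi_1/4 .
\]
For $K$ large we thus have $|Y|\le\frac12$ in this region. Because $|t(x\pm\ih)|^2=1+Y(x)$ and $|t|\le2$, we also have
\begin{equation}\label{eq:logplus}
\log^+|t(x\pm\ih)|\le C\min\big(1,(\delta\sinh\pi x)^4\big),\qquad x\in\R,
\end{equation}
with $C$ independent of $A$. Near $x=0$ we used \eqref{eq:Y1} again.

\emph{Step 2: the energy controls $t$ on $\R$.} Let $\log\mathcal O(\lambda)=\int\log^+|t(x+\ih)|\,dx/\cosh\pi(\lambda-x)$. Then $B=t/\mathcal O$ is bounded by $1$ in $\cS$ and real on $\R$. By \eqref{eq:logplus}, $0\le\log\mathcal O(x)\le C\delta e^{\pi|x|}$, and $\log\mathcal O$ and its derivative are $O(\delta)$ at $\ih$. By \eqref{eq:charges}, $|B(\ih)|=1$ and
\[
0\le\beta:=\lim_{\epsilon\downarrow0}\frac{1-|B(\ih-i\epsilon)|}\epsilon=\frac{2\pi^2}NH+O(\delta).
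\]
Use the half-plane coordinate $z=ie^{-\pi\lambda}$, in which $\ih$ becomes $1$. Julia's lemma states that
\[
\frac{|B(\lambda)-B(\ih)|^2}{1-|B(\lambda)|^2}\le\frac\beta\pi\,\frac{|z-1|^2}{2\Im z},
\]
unless $B$ is constant. Hence $|B(x)-B(\ih)|\le C\beta e^{\pi|x|}$ for real $x$. As $B(0)$ is real, $B(\ih)$ is within $C\beta$ of a sign $\varsigma'$. Therefore
\begin{equation}\label{eq:julia}
|t(x)-\varsigma'|\le C(\beta+\delta)e^{\pi|x|},\qquad x\in\R .
\end{equation}

\emph{Step 3: from $\R$ to the closed strip.} There is $\eta_0>0$ with the following property. If $|Y|\le\frac12$ for $|\Re\lambda-x_0|\le4$, $|\Im\lambda|\le\xi_1/4$, and $\int_{x_0-1}^{x_0+1}|t-\varsigma|^2\le\eta_0$, then $|t-\varsigma|\le\frac14$ on $x_0+\cS_1$.

To see this, take a sequence of such functions, translated to $x_0=0$, whose integrals tend to $0$. By Montel's theorem they tend to $\varsigma$ locally uniformly in the open strip. By \eqref{eq:inv} they have no zeros near its boundary. So $\log(2/|t|)$ is eventually a nonnegative harmonic function on $\cS_4$, uniformly bounded at the centre and on the horizontal sides. By the Poisson representation it is uniformly bounded on $\cS_3$. Now \eqref{eq:inv} bounds $t$ on a fixed neighbourhood of $\cS_2$, and Vitali's theorem gives $t\to\varsigma$ uniformly on $\cS_1$.

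\emph{Step 4: conclusion.} Suppose $r<r_*$. By Step 3 and the maximality of $r$, \eqref{eq:detect} holds at $x_0=r$ or at $x_0=-r$. Then \eqref{eq:julia} gives $c\le He^{\pi r}/N+Ce^{-\pi A}$. For $A$ large this yields $H\ge cNe^{-\pi r}$. If instead $r=r_*$, then $\beta\ge0$ gives $H\ge-C$. So for suitable $C_0$ we always have $\Lambda\ge1$ and $e^{\pi r}\ge cN/\Lambda$.

If $r\ge2$, Lemma \ref{lem:anti} applies to a constant multiple of $F=\log\varsigma t$, by \eqref{eq:inv} and \eqref{eq:Y2}. Together with \eqref{eq:charges} it gives (a), and also $\Lambda\le CNe^{-\pi r}$. Consequently, $\Lambda\ge C_1$ forces $r<r_*$ and $e^{\pi r}\le C\max(1,N/\Lambda)$. This is (b).
\end{proof}

Let $Q_E$ be the projection onto $\Lambda\le E$. Since $\|\partial_\alpha^2H\|\le C$ and $\Lambda\ge1$ at every twist, Taylor's formula gives $\pm\beta J_0\le\Lambda+C\beta^2$ for all $\beta$. Hence
\begin{equation}\label{eq:twistbound}
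\pm J_0\le C\Lambda,\qquad\Lambda|_{\alpha+\beta}\le C(1+\beta^2)\Lambda|_\alpha,\qquad\|Q_EJ_0Q_E\|\le C\sqrt E .
\end{equation}

\begin{lemma}\label{lem:Z}
Let $E\le cN$, and let $\Pi\le Q_E$ be a nonzero joint spectral projection on which $m,\varsigma,p$ are constant. Then $|m|\le CE$. For $Ee^{\pi|\Re\lambda|}\le cN$ and $|\Im\lambda|\le\frac14$,
\[
\Pi Z(\lambda)\Pi=-\frac{2i\varsigma}N\,\Pi(J_0\cosh\pi\lambda+m\sinh\pi\lambda)\Pi+O\big((Ee^{\pi|\Re\lambda|}/N)^2\big).
\]
\end{lemma}

\begin{proof}
The operator $\partial_\alpha t$ is the average of the translates of $-i\pi Z$. It is therefore bounded, and $\Pi\,\partial_\alpha t\,\Pi=-i\pi\Pi Z\Pi$. Likewise, $\partial_\alpha Y$ is an average of translates of $-2\pi i\tr(S^z\mathsf Y)$. Put $F=\frac12\Pi(t^{-1}\partial_\alpha t+\partial_\alpha t\,t^{-1})\Pi$ and $t_\pm=t(x\pm\ih)$. Differentiating $t_+t_-=t_-t_+=1+Y$ gives
\[
F(x+\ih)+F(x-\ih)=\tfrac12\Pi\big(t_+^{-1}\partial_\alpha Y\,t_-^{-1}+t_-^{-1}\partial_\alpha Y\,t_+^{-1}\big)\Pi .
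\]
By \eqref{eq:Y2}, Lemma \ref{lem:anti} applies with $e^{\pi r}=c_0N/E$. By \eqref{eq:charges}, $F(\ih)=-2\pi im\Pi/N$ and $F'(\ih)=-2\pi^2i\,\Pi J_0\Pi/N$. Finally, $t=\varsigma+O(Ee^{\pi|\Re\lambda|}/N)$ on the range of $\Pi$.
\end{proof}

\subsection{Dependence on the interaction}

Up to a scalar factor, the $t(x)$, $x\in\R$, are commuting self-adjoint matrices that are analytic in $g$. By Rellich's theorem \cite[Ch.~II, \S6]{Kato} there is an orthonormal basis of joint eigenvectors that is analytic in $g\in[0,g_1]$. We call its members \emph{branches}.

\begin{prop}[Flow of the energies]\label{prop:flow}
Fix $E$ and $m$. Let $\psi(g)$ be a branch of charge $m$ and energy $\varepsilon(g)$, with $\Lambda\le E$ on $[g',g'']$. There are joint spectral projections $\Pi(g)$ with $\Pi\psi=\psi$, on whose range $\rho_0=m$ and $H=\varepsilon(g)+o(1)$, such that
\begin{equation}\label{eq:flow}
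\varepsilon(g'')-\varepsilon(g')=\frac12\int_{g'}^{g''}\big(\|\Pi J_0\psi\|^2-m^2\big)\,dg+o(1).
\end{equation}
The errors vanish as $N\to\infty$, uniformly in $g',g'',\alpha$ and the branch.
\end{prop}

\begin{proof}
Constants may now depend on $E$. Let $t_\psi$ be the eigenvalue of $t$ on $\psi$. Fix a small $s>0$, define $x$ by $e^{\pi x}=sN$, and put $\mu=x+iy$, $\mu'=-x+iy$. Here $y=\frac14$ if $|\xi-\frac12|\le\frac18$, and $y=0$ otherwise. With this choice the points $\mu\pm i\xi$ have distance at least $\frac18$ from $\partial\cS$. Let $\Theta=R^{-1}\partial_gR$ and
\[
W(\lambda)=\tr_{ab}\big(\Theta_{ab}(\lambda-\mu)M_a(\lambda)M_b(\mu)\big),\qquad
F(\lambda)=\frac{\langle\psi,W(\lambda)\psi\rangle}{t_\psi(\lambda)t_\psi(\mu)} .
\]
We consider $F$ on $\cS_r$, where $e^{\pi r}=c_0N/E$.

The following properties of $\Theta$ can be read off from \eqref{eq:eig}. It is odd. In $|\Im u|\le\frac34$ its only possible singularities are simple poles at $\pm i\xi$. Away from these, $\Theta$ and $R^{\pm1}$ are bounded uniformly in $g$. Uniformity as $g\to0$ holds because $\partial_\gamma\log\sinh\gamma v=v\coth\gamma v$ is uniformly Lipschitz in $v$ and the kernel defining $\log\kappa$ has mass one. Finally, for each $g_0>0$,
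\begin{equation}\label{eq:Thetalim}
\Theta(u)\to-\tfrac{i\pi}2\,\sigma^z\otimes\sigma^z\quad\text{as }\Re u\to-\infty,\text{ uniformly in }g\ge g_0 .
\end{equation}

\emph{Step 1: $F$ is almost antiperiodic.} Let $\lambda_\pm=v\pm\ih$ with $v\in[-r,r]$, and $\mathsf R=R_{ab}(\lambda_+-\mu)R_{a'b}(\lambda_--\mu)$. Since $\mathsf R^{-1}\partial_g\mathsf R=R_{a'b}^{-1}\Theta_{ab}R_{a'b}+\Theta_{a'b}$, relation \eqref{eq:YB} gives
\[
\tr_{aa'b}\big(\mathsf R^{-1}\partial_g\mathsf R\;M_a(\lambda_+)M_{a'}(\lambda_-)M_b(\mu)\big)=W(\lambda_+)t(\lambda_-)+t(\lambda_+)W(\lambda_-).
\]
Both $\mathsf R$ and $M_aM_{a'}$ are triangular for the same $g$-independent flag. The singlet block of $\mathsf R$ is the constant $-1$, so only $\mathsf Y(v)$ contributes to the trace. By \eqref{eq:Y2}, $|F(\lambda_+)+F(\lambda_-)|\le C(N^{-1}\sinh\pi v)^4$.

If $\mu\pm i\xi\in\cS$, then $F$ may have a pole there. The residue of $\Theta$ is a bounded multiple of the projection onto the image of the singlet under $\sigma_a^z$. Since $\cL^1(\mu\pm i\xi)=-\sigma_a^z\cL^1(\mu\mp i)\sigma_a^z$, fusion shows that the residue of $F$ is $O(|\varrho_\pm(\mu)|^N)$, where
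\[
\varrho_\pm(\mu)=\frac{\sh(\mu\pm\ih)\sh(\mu\mp\frac{3i}2)}{\kappa(\mu)\kappa(\mu\pm i\xi)} .
\]
On both edges of the strip $\{\mu:\mu,\mu\pm i\xi\in\cS\}$ we have $|\varrho_\pm|=r_1$. By \eqref{eq:rates} and subharmonicity, $\log|\varrho_\pm|\le-ce^{-\pi x}$. The residues are thus $O(e^{-c/s})$. In \eqref{eq:cauchy} they change $F-F_0$ by $O(e^{-c/s})$ at $\lambda=\mu,\mu'$. Writing $F_0=\beta_+e^{\pi\lambda}+\beta_-e^{-\pi\lambda}$, we obtain
\begin{equation}\label{eq:F0}
F(\mu)=F_0(\mu)+O(s^3),\qquad F(\mu')=F_0(\mu')+O(s^3),\qquad F(\ih)=i(\beta_+-\beta_-).
\end{equation}

\emph{Step 2: two exact values.} Since $\Theta(0)=0$, we have $F(\mu)=0$. For any matrix $X$ we have $\tr_a(X_aM_a(\ih))=t(\ih)G_N^{-1}X_NG_N$. Moreover, $G_N^{-1}\Theta_{Nb}G_N=G_b\Theta_{Nb}G_b^{-1}$ and $\Theta(\ih-\mu)\cL(\mu)=-\partial_g\cL(\mu)$. So $-t(\ih)^{-1}W(\ih)$ is $t(\mu)$ with its $N$-th Lax operator differentiated in $g$. Translation invariance and the Hellmann--Feynman formula give $F(\ih)=-N^{-1}\partial_g\log t_\psi(\mu)$. Solving \eqref{eq:F0} for $\beta_\pm$, we find
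\begin{equation}\label{eq:dg}
\partial_g\log t_\psi(\mu)=is^{-1}e^{i\pi y}F(\mu')+O(s^2)+o(1).
\end{equation}

\emph{Step 3: the value at $\mu'$.} Let $\Pi$ project onto the joint eigenvectors $\phi$ of charge $m$ with $\int_\R|t_\phi-t_\psi|^2\le(\log N)^{-1/2}$. Along any sequence of such $\phi$ the energy stays bounded. Otherwise Proposition \ref{prop:spec}(b) would give intervals on which $t_\phi$ stays away from $\pm1$ while $t_\psi-\varsigma\to0$. Now apply \eqref{eq:exp} on unit intervals where $e^{\pi|\lambda|}/N$ is small but bounded below. It shows that $\phi$ and $\psi$ have the same sign, and that their values of $\ell$ and $\bar\ell$ differ by $o(1)$. So they have the same $p$, and $\Pi$ has the stated properties.

In the charge-$m$ sector write $1-\Pi=\Pi_-+\Pi_+$, according to which half-line carries the larger part of $\int|t_\phi-t_\psi|^2$. By Lemma \ref{lem:comm},
\[
\|\Pi_-Z(\mu)\psi\|^2\le2(\log N)^{1/2}\int_{-\infty}^0\|[t(v),Z(\mu)]\psi\|^2dv\le\frac{C(\log N)^{1/2}}x\to0 .
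\]
In the same way $\|\Pi_+Z(\mu')^*\psi\|\to0$. Put $D=\|\Pi J_0\psi\|^2-m^2$. For $g\ge g_0$, \eqref{eq:Thetalim} and Lemma \ref{lem:Z} now give
\[
F(\mu')=-\frac{i\pi}2\,\frac{\langle\psi,Z(\mu')\Pi Z(\mu)\psi\rangle}{t_\psi(\mu')t_\psi(\mu)}+o(1)=\frac{i\pi}2s^2D+O(s^3)+o(1).
\]

\emph{Step 4: integration.} By \eqref{eq:dg}, $\partial_g\log t_\psi(\mu)=-\frac\pi2se^{i\pi y}D+O(s^2)+o(1)$ for $g\ge g_0$. For $g<g_0$ this derivative is $O(1/s)$, since $F(\mu')$ is bounded. On the other hand,
\[
\log\varsigma t_\psi(\mu)=-\pi se^{i\pi y}(\varepsilon+p)+O(s^3)+o(1),
\]
and $\varsigma,p$ are constant along the branch. Integrate over the at most three intervals on which $y$ is constant. This gives \eqref{eq:flow} with the error $O(s+g_0s^{-2})+o(1)$. Let $N\to\infty$, then $g_0\to0$, then $s\to0$.
\end{proof}

At $g=\frac12$ the fermions are free. In the charge-$m$ sector there are $N/2+m$ of them. They occupy modes $\nu\in\Z+\frac12(N/2+m-1)$ modulo $N$, with energies $-\frac N{2\pi}\cos\frac{2\pi(\nu+\alpha)}N$, and $H$ contains the constant $N^2/2\pi^2$. Expanding at the two Fermi points shows that the spectrum converges to
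\begin{equation}\label{eq:levels}
\frac{m^2}{4k}+k(\alpha+w)^2-\frac1{12}+n,\qquad w\in\Z,\ n=0,1,\dots,
\end{equation}
with $k=1$. The multiplicity of $(w,n)$ is the number of pairs of partitions of total size $n$.

Let $\varepsilon_1^{(N)}(g,\alpha)\le\varepsilon_2^{(N)}(g,\alpha)\le\cdots$ be the eigenvalues of $H$ at fixed charge $m$. By \eqref{eq:twistbound}, the integrand in \eqref{eq:flow} is bounded in absolute value by $C(\Lambda+m^2)$, with $C$ \emph{independent of $E$}. By Gronwall's inequality, a branch with $\Lambda\le E$ at one point has $\Lambda\le C(E+m^2)$ on all of $[0,g_1]$, once $N$ is large. Comparing with $g=\frac12$, and using $\pm J_0\le C\Lambda$ for the dependence on $\alpha$, we obtain the following from the Arzel\`a--Ascoli argument.

\begin{lemma}\label{lem:compact}
Every sequence of lengths has a subsequence along which each $\varepsilon_i^{(N)}$ converges locally uniformly to a continuous function $\varepsilon_i(g,\alpha)$. Moreover, $\varepsilon_i\to\infty$ locally uniformly as $i\to\infty$.
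\end{lemma}

\section{Approximation of conformal symmetries}\label{sec:conf}

\subsection{Energy bounds}

\begin{prop}\label{prop:bounds}
Let $n\ne0$, $O_n\in\{H_n,\rho_n\}$ and $E\ge1$. Then
\begin{equation}\label{eq:ebound}
\|O_nQ_E\|\le Cn^2E^6,\qquad\lim_{E'\to\infty}\limsup_{N\to\infty}\|(1-Q_{E'})O_nQ_E\|=0 .
\end{equation}
For joint eigenvectors $\phi,\psi$ of bounded energy,
\begin{equation}\label{eq:chiral}
(\ell_\phi-\ell_\psi)(\bar\ell_\phi-\bar\ell_\psi)\langle\phi,O_n\psi\rangle\to0 .
\end{equation}
\end{prop}

\begin{proof}
We use the following inequality \cite[\S VII.2]{Bha}. Let $T=T^*$ commute with the projections $\Pi,\Pi'$, and suppose that $T\le a$ on one of them and $T\ge a+\eta$ on the other. Then
\begin{equation}\label{eq:heinz}
\|\Pi'X\Pi\|\le\eta^{-1}\|\Pi'[T,X]\Pi\|\quad\text{for every }X .
\end{equation}
Let $E_1=C_2(E+|n|)$ with $C_2$ large, and choose small constants $\epsilon\gg\delta_1\gg\delta_0$. If $E_1^2\ge\delta_0N|n|$, the first bound follows from $\|O_n\|\le CN^2$. So assume $E_1^2<\delta_0N|n|$.

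Split $Q_E$ into $O(E^3)$ projections $\Pi$ on which $m,\varsigma,p$ are constant and $H$ varies by at most $\frac14$. Since $UO_nU^{-1}=e^{2\pi in/N}O_n$, the states with $\Lambda\le c_0N$ that are reached from $\Pi$ have the same $m$ and $\varsigma$, and momentum $p-n$. We divide the target states into three ranges, with $\delta\le\delta_1$.

\emph{The range $\Lambda\le E_1$.} Split the targets according to whether their energy lies below that of all states in $\Pi$. In each of the two classes, one of $\ell,\bar\ell$ differs from all its values on $\Pi$ by at least $|n|/4$, in a fixed direction. Take $e^{\pi x}=\epsilon N(|n|/E_1^3)^{1/2}$. By \eqref{eq:exp}, one of $t(\pm x)$ separates the class from $\Pi$ by $c(|n|/E_1)^{3/2}\ge cE^{-3/2}$. By \eqref{eq:double} and \eqref{eq:heinz}, this range contributes at most $Cn^2E^3$.

\emph{The range $E_1\le\Lambda\le\delta N$.} On a dyadic shell $D\le\Lambda\le2D$, both $\ell$ and $\bar\ell$ are at least $D/4$, because the momentum is small. For $e^{\pi x}=\epsilon N/D$, both $t(x)$ and $t(-x)$ separate the shell from $\Pi$ by a constant. By \eqref{eq:double} with $\lambda=-\mu=x$, the shell contributes at most $Cn^2/\log(N/D)$. The shells are orthogonal, so together they contribute at most $Cn^2|\log\delta|^{-1/2}$.

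\emph{The range $\Lambda\ge\delta N$.} We have $[H,[H,O_n]]=n^2N^2X$, where $X$ is an average over the chain of uniformly bounded operators of bounded range. For $\rho_n$ this is immediate from \eqref{eq:latalg}. For $H_n$ we also use $[H,P_0]=0$: a local operator whose translates sum to zero is a difference of two consecutive translates of a local operator. It follows that the real and imaginary parts $X'$ of $X$ satisfy $\|[X',[\Lambda,X']]\|\le C$. The identity
\[
2X'\Lambda X'=X'^2\Lambda+\Lambda X'^2+[X',[\Lambda,X']]
\]
then gives $\|\Lambda^{1/2}XQ_E\|^2\le CE$. By \eqref{eq:heinz} with $T=H$, this range contributes at most $Cn^2\delta^{-2}(E/\delta N)^{1/2}$.

Taking $\delta=\delta_1$ proves the first bound in \eqref{eq:ebound}. Letting $N\to\infty$ and then $\delta\to0$ proves the second. For \eqref{eq:chiral}, take the matrix element of \eqref{eq:double} with $\lambda=-\mu=x$ and $e^{\pi x}=sN$, insert \eqref{eq:exp}, and let $N\to\infty$ and then $s\to0$.
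\end{proof}

\subsection{The algebra of a scaling limit}

Fix $m,g,\alpha$. Map an energy-ordered joint eigenbasis of the charge-$m$ sector to the standard basis of $\cK=\ell^2(\mathbb N)$, and let $\cD$ be the span of the latter basis. Along a subsequence, all energies, momenta and signs converge, and so do all matrix elements of $H_n$ and $\rho_n$. We call the result a \emph{scaling limit}. Until Section \ref{sec:final}, bold symbols and $L_n,a_n$ denote operators on $\cD$, which are not yet identified with those on $\cF$.

\begin{lemma}\label{lem:algebra}
In a scaling limit, $H_n$ and $\rho_n$ converge strongly on $\cD$, and $P_n$ and $J_n$ converge as forms on $\cD$. For $n\ne0$ the limits are
\[
\bH_n=L_n+\bar L_{-n},\quad\bP_n=L_n-\bar L_{-n},\quad\brho_n=a_n+\bar a_{-n},\quad\bJ_n=a_n-\bar a_{-n}.
\]
Here $L_n=L_{-n}^*$ and $a_n=a_{-n}^*$ lower $\ell$ by $n$ and preserve $\bar\ell$. For $n,l,n+l\ne0$,
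\begin{equation}\label{eq:witt}
[L_n,L_l]=(n-l)L_{n+l},\qquad[L_n,a_l]=-la_{n+l},\qquad[a_n,a_l]=0 .
\end{equation}
The analogous statements hold for the barred operators, which commute with the unbarred ones. Moreover,
\[
[a_n,a_{-n}]=[\bar a_n,\bar a_{-n}]=n\bk,\quad[L_n,a_{-n}]=nb_n,\quad[\bar L_n,\bar a_{-n}]=n\bar b_n,\quad\bJ_0=b_n-\bar b_{-n},
\]
where $\bk,b_n,\bar b_n$ commute with all these operators and with $\ell,\bar\ell$.
\end{lemma}

\begin{proof}
Strong convergence follows from \eqref{eq:ebound} and Lemma \ref{lem:compact}. It also holds for the adjoints, so commutators converge as forms and \eqref{eq:latalg} passes to the limit. The operators $\bH_n,\brho_n$ lower $p=\ell-\bar\ell$ by $n$, so \eqref{eq:chiral} gives their decomposition. Commutators with $\bH_0$ give $\bP_n$ and $\bJ_n$. Proposition \ref{prop:spec} gives $\bP_0=p$.

Now sort the terms of \eqref{eq:latalg} by their bidegree, that is, by the change they cause in $(\ell,\bar\ell)$. For $n,l\ne0$, the four terms of each commutator have the bidegrees
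\[
(-n-l,0),\quad(0,n+l),\quad(-n,l),\quad(-l,n).
\]
As $n\bJ_0=[\bH_n,\brho_{-n}]$ for every $n$, the operator $\bJ_0$ has bidegree zero. We can thus read off \eqref{eq:witt}, the formula for $\bJ_0$, the equality $[a_n,a_{-n}]=[\bar a_n,\bar a_{-n}]$, and the vanishing of the mixed commutators for $n\ne l$. By \eqref{eq:witt} every generator is a multiple of a commutator of generators with large indices. This settles the mixed commutators with $n=l$.

Commuting $[a_n,a_l]=0$ with $L_{-n-l}$ shows that $[a_n,a_{-n}]/n$ does not depend on $n$. The operator $\bk$ is central because it is both barred and unbarred. The Jacobi identity and \eqref{eq:witt} show that $b_n$ commutes with $L_j$ and $a_j$ for $j\ne\pm n$, and hence with all generators.
\end{proof}

Since the energy is bounded below, $\bk\ge0$. Each eigenspace of $\bk$ is a direct sum of Fock modules, except that the currents vanish where $\bk=0$. Hence, for real smooth $\chi$, the operator $\brho(\chi)$ is essentially self-adjoint on $\cD$, and its unitary group acts smoothly on the space $\cD^\infty$ of smooth vectors of $\bH_0$.

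By \eqref{eq:ebound} and dominated convergence, $H(f)$ and $\rho(f)$ converge strongly on $\cD$ whenever $\sum n^2|\hat f_n|<\infty$. For smooth $f$ the limits act continuously on $\cD^\infty$. Strong convergence of self-adjoint operators on a core of the limit implies strong convergence of their unitary groups \cite[Theorems VIII.21, VIII.25]{RS}. In particular, $e^{i\rho(\chi)}\to e^{i\brho(\chi)}$.

\subsection{Change of the twist}

\begin{lemma}\label{lem:twist}
Consider a scaling limit at twist $\alpha$, and let $\beta\in\R$. Every scaling limit at twist $\alpha+\beta$ along a further subsequence can be realized on the same domain $\cD$, with
\[
\bH_n'=\bH_n+\beta\bJ_n+\beta^2\bk\,\delta_{n,0},\qquad\bP_0'=\bP_0+\beta m .
\]
\end{lemma}

\begin{proof}
Pass to a subsequence along which the overlaps of the two lattice eigenbases converge. By \eqref{eq:twistbound} the two operators $\Lambda$ bound each other. So, by Lemma \ref{lem:compact}, the limiting overlap matrix is unitary, and we use it to identify the two Hilbert spaces. The formula for $\bP_0'$ follows from \eqref{eq:charges}, because $U$ does not depend on the twist.

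Locally the twist is a gauge transformation. Let $f$ be real, smooth and supported in a proper arc. Choose a real smooth periodic $\chi$ with $\chi'=\beta$ near this arc. For large $N$ we have the exact identity $e^{i\rho(\chi)}H(f)|_{\alpha+\beta}=H(f)|_\alpha\,e^{i\rho(\chi)}$. In the limit,
\[
\langle\psi,e^{i\brho(\chi)}\bH'(f)\phi\rangle=\langle\bH(f)\psi,e^{i\brho(\chi)}\phi\rangle
\]
for $\psi\in\cD$ and for $\phi$ in the span $\cD'$ of the second eigenbasis. By continuity this extends to $\psi\in\cD^\infty$.

Lemma \ref{lem:algebra} gives $i[\bH(f),\brho(\chi)]=\bJ(f\chi')$ and $i[\bJ(f),\brho(\chi)]=2\bk\int f\chi'\frac{d\theta}{2\pi}$. Therefore
\[
e^{-i\brho(\chi)}\bH(f)e^{i\brho(\chi)}=\bH(f)+\beta\bJ(f)+\beta^2\bk\hat f_0\quad\text{on }\cD^\infty .
\]
A partition of unity now gives the formula for $\bH_n'$ as a form on $\cD\times\cD'$. For $n=0$ the right-hand side is diagonal in an orthonormal basis of $\cD$, and the left-hand side in one of $\cD'$. So the two operators have the same finite-dimensional eigenspaces, and $\cD'=\cD$.
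\end{proof}

\subsection{Identification of the spectrum}

Fix $m$ and a subsequence as in Lemma \ref{lem:compact}. The operators $\bH_0,\bJ_0,\bk$ commute. By Lemma \ref{lem:twist}, for each $g$ the numbers $\varepsilon_i(g,\alpha)$ are therefore the values of a countable family of polynomials $q(\alpha)$ of degree at most two. We call them the \emph{levels}. The family and its multiplicities are unique, as one sees at a twist where no two distinct polynomials cross.

In any scaling limit at $(g,\alpha)$, the joint eigenvalues of $(\bH_0,\bJ_0,\bk)$ are $(q,q',q''/2)$. Thus \eqref{eq:twistbound} gives $q'^2\le C(q+C_0)$. In particular, $0\le q''\le C$, and only finitely many levels meet a given compact subset of the plane.

\begin{prop}\label{prop:levels}
For every $g$, the levels are the polynomials \eqref{eq:levels} with $k=1/(2(1-g))$ and the stated multiplicities.
\end{prop}

\begin{proof}
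Let $q_g$ be a solution, in polynomials of degree at most two, of
\begin{equation}\label{eq:HJ}
\partial_gq=\tfrac12\big((\partial_\alpha q)^2-m^2\big).
\end{equation}
We claim that the multiplicity $\nu(g)\ge0$ of $q_g$ as a level at $g$ is locally constant.

Fix $g_0$. Choose a compact interval $I$ with nonempty interior and $\eta>0$ such that all other levels at $g_0$ have distance at least $3\eta$ from $q_{g_0}$ on $I$. By continuity of the $\varepsilon_i$, for $g$ near $g_0$ exactly $\nu(g_0)$ levels lie within $\eta$ of $q_g$ on $I$, and the others have distance at least $2\eta$. If $\nu(g_0)=0$, we are done. Otherwise let $\delta(g)$ be the largest deviation of the nearby levels from $q_g$ on $I$. This is a continuous function with $\delta(g_0)=0$. As the levels have degree at most two, their slopes differ from $\partial_\alpha q_g$ by at most $C\delta(g)$ on $I$.

Fix $\alpha\in I$. For large $N$ the corresponding cluster of lattice eigenvalues consists of $\nu(g_0)$ branches. Let $\Pi_{\rm cl}$ be its spectral projection. The slopes are the eigenvalues of $\bJ_0$ in every scaling limit, so for each $g$
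\[
\limsup_N\|\Pi_{\rm cl}(J_0-\partial_\alpha q_g)\Pi_{\rm cl}\|\le C\delta(g).
\]
In Proposition \ref{prop:flow} we have $\Pi\le\Pi_{\rm cl}$ and $\Pi\psi=\psi$. Hence $\|\Pi J_0\psi\|^2=(\partial_\alpha q_g)^2+O(\delta(g))+o(1)$. Subtract the integral of \eqref{eq:HJ} from \eqref{eq:flow}, use bounded convergence, and take the supremum over $\alpha\in I$. We get $\delta(g)\le C|\int_{g_0}^g\delta|$, so $\delta=0$ near $g_0$. This proves the claim.

The polynomials \eqref{eq:levels} solve \eqref{eq:HJ}, because $\partial_gk=2k^2$. So they have the same multiplicities as at $g=\frac12$. Conversely, take any level at any $g$ as initial value for \eqref{eq:HJ}. The solution remains a level as long as it exists. Its leading coefficient thus stays bounded, and it extends to $g=\frac12$. There it is one of the free-fermion levels, and uniqueness for \eqref{eq:HJ} finishes the proof.
\end{proof}

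\subsection{Convergence of the KS approximants}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Consider a scaling limit at $(m,g,\alpha)$. By Proposition \ref{prop:levels}, $\bk=k$, and $\bJ_0$ has the eigenvalues $2k(\alpha+w)$, $w\in\Z$. Each eigenspace of $\bJ_0$ is invariant under the operators of Lemma \ref{lem:algebra}. Its vector of lowest energy generates a Fock module of the two currents. By the multiplicities in \eqref{eq:levels}, this module is the whole eigenspace. So $b_n$ and $\bar b_n$ are scalars on it.

Complex conjugation in the $\sigma^z$-basis, composed with the reflection $j\mapsto-j$, is an antiunitary operator commuting with all $H_n$ and $\rho_n$. Along a subsequence it converges to an antiunitary on $\cK$. The limit commutes with $L_n$, $a_n$ and $\bJ_0$, which are real linear combinations of the $\bH_n$, the $\brho_n$ and their commutators. Hence $b_n$ is real, and $b_{-n}=b_n^*=b_n$.

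The Jacobi identity for $L_n,L_l,a_{-n-l}$ gives $(n-l)b_{n+l}=nb_n-lb_l$ for $n,l,n+l\ne0$. The case $(n,l)=(2,-1)$ shows that $b_2=b_1$. Induction with $l=1$ shows that all $b_n$ equal one number $a_0$. Likewise $\bar b_n=\bar a_0$. By Lemma \ref{lem:algebra}, $a_0-\bar a_0=2k(\alpha+w)$. By Lemma \ref{lem:twist},
\[
[\bH_1+\beta\bJ_1,\bH_{-1}+\beta\bJ_{-1}]=2(\bP_0+\beta m),
\]
and the terms linear in $\beta$ give $a_0+\bar a_0=m$. The eigenspace is therefore $\cF_{m,w}$.

For $n\ne0$, the difference between $L_n$ and $\frac1{2k}\sum:\!a_la_{n-l}\!:$ commutes with all currents. It is thus a scalar on $\cF_{m,w}$, and it vanishes because it changes the energy. The same holds for $\bar L_n$. The spectrum gives $\bH_0=L_0+\bar L_0-\frac1{12}$, and $\bP_0=\frac12[\bH_1,\bH_{-1}]=L_0-\bar L_0$. So every scaling limit is unitarily equivalent to $\cF_m=\bigoplus_w\cF_{m,w}$ with the operators of the introduction.

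It remains to remove the subsequences. Consider the isometries $V$ from the charge-$m$ sector into $\cF_m$ that map an energy-ordered eigenbasis to an initial segment of such a basis of $\cF_m$. Fix an eigenbasis $(\phi_i)$ of $\cF_m$ and put
\[
\operatorname{err}_N(V)=\sum_{n,i}2^{-|n|-i}\min\big(1,\|(VH_nV^*-\bH_n)\phi_i\|+\|(V\rho_nV^*-\brho_n)\phi_i\|\big).
\]
Every subsequence has a further subsequence along which $\inf_V\operatorname{err}_N(V)\to0$, so the whole sequence tends to $0$. Choose $V_{N,m}$ within $1/N$ of the infimum, and let $V_N=\bigoplus_mV_{N,m}$.

By Lemma \ref{lem:Z}, only boundedly many charges occur below a given energy. This and Proposition \ref{prop:levels} give (i). Statement (ii) follows from \eqref{eq:ebound} by dominated convergence. Statement (iii) follows from (ii) and \eqref{eq:latalg}, since commutators converge as forms and $\bQ_E$ has finite rank.
\end{proof}

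\begin{proof}[Proof of Theorem \ref{thm:B}]
Summation by parts gives $\tilde H_n=H_n+g[n]\rho_n$. By Theorem \ref{thm:A}(ii), this converges on finite-energy vectors to $(L_n+gna_n)+(\bar L_{-n}+gn\bar a_{-n})-\frac1{12}\delta_{n,0}$, and its adjoint converges as well. From $[L_n,a_l]=-la_{n+l}$ and $[a_n,a_l]=kn\delta_{n+l,0}$, the operators in the theorem satisfy the Virasoro relations with central charge $1-12kg^2=\mathsf c$. The identity $[\tilde H_n,\tilde H_l]=[n-l]\tilde P_{n+l}$ then identifies the form limit of $\tilde P_n$ as the difference of the two chiral parts.
\end{proof}

\section{Approximation of correlation functions}\label{sec:corr}

\begin{proof}[Proof of Theorem \ref{thm:C}]
At $\alpha=0$ the lowest eigenvalue of $\bH_0$ is simple. By Theorem \ref{thm:A}(i), $V_N\Omega_N\to\Omega$ for a suitable choice of phases. For real smooth $f$ and $\chi$, the operator $\bH(f)+\brho(\chi)$ is essentially self-adjoint on the finite-energy vectors. This follows from the linear energy bounds for the stress tensor and the current \cite{BSM} and the commutator theorem \cite[Theorem X.37]{RS}.

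By Theorem \ref{thm:A}(ii), the operators $V_N(H(f)+\rho(\chi))V_N^*$ converge strongly on this core. Their exponentials therefore converge strongly, and so do finite products of exponentials. Since $V_Ne^{iX}=e^{iV_NXV_N^*}V_N$, the first formula follows.

For the second formula, Theorem \ref{thm:A}(i) gives $V_NQV_N^*=\bQ_E$ for large $N$, because $V_N$ maps eigenvectors to eigenvectors. Now apply Theorem \ref{thm:A}(iii) to each factor. In the limit the projections can be omitted, as all intermediate vectors have energy below $E$.
\end{proof}

\end{document}
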